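# A necessary and sufficient condition on the obstacle for global existence under the null condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metcalfe and Sogge proved small data global existence for null-form wave systems outside obstacles in $\mathbb R^3$ with exponential local energy decay. We determine exactly which obstacles admit such a theorem. Small data global existence holds for all multiple speed quasilinear null systems if and only if the cutoff resolvent is polynomially bounded. Outside every other obstacle, one fixed quadratic null system blows up in finite time for arbitrarily small, smooth, compactly supported data.

## 1. Introduction

Let $\mathcal K\subset\{|x|<1\}\subset\mathbb R^3$ be a nonempty compact obstacle with smooth boundary and connected exterior $\Omega$. Put $\Omega_R=\Omega\cap\{|x|<R\}$, $\partial=(\partial_t,\nabla)$, $\Box_c=\partial_t^2-c^2\Delta$ and $\Box=\Box_1$. Given speeds $c_1,\dots,c_D>0$, consider
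$$
\begin{gathered}
\Box_{c_I}u^I=F^I:=\sum\gamma^{IJ,jk}(u,\partial u)\,\partial_j\partial_ku^J+B^I(u,\partial u),\\
u|_{\partial\Omega}=0,\qquad (u,\partial_tu)|_{t=0}=(f,g).
\end{gathered}\tag{1}
$$
The functions $\gamma$ and $B$ are smooth and real, and $\gamma^{IJ,jk}=\gamma^{JI,jk}=\gamma^{IJ,kj}$. We call (1) a **null system** if
$$
F^I=\sum A^{I,jk}_{JL}\partial_ju^J\partial_ku^L+\sum B^{IJ,jk}_{L,l}\partial_lu^L\partial_j\partial_ku^J+\text{terms of order}\ge3,
$$
and, whenever $c_I=c_J=c_L$ and $\xi_0^2=c_I^2(\xi_1^2+\xi_2^2+\xi_3^2)$,
$$
\sum_{j,k}A^{I,jk}_{JL}\xi_j\xi_k=0,\qquad \sum_{j,k,l}B^{IJ,jk}_{L,l}\xi_j\xi_k\xi_l=0 .
$$
Data are always smooth on $\overline\Omega$ and satisfy the compatibility conditions to infinite order.

### Previous results

Keel, Smith and Sogge [KSS] proved small data global existence outside star-shaped obstacles. Metcalfe and Sogge [MS] assumed only that linear Dirichlet waves with data supported in $|x|\le4$ satisfy
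$$
\|\partial v(t)\|_{L^2(\Omega_4)}\le Ce^{-ct}\|\partial v(0)\|_{H^1}.\tag{2}
$$
They treated a subclass of the quadratic null systems, with data small in the norm
$$
\sum_{|\alpha|\le N}\|\langle x\rangle^{|\alpha|}\nabla^\alpha f\|_{L^2}+\sum_{|\alpha|\le N-1}\|\langle x\rangle^{1+|\alpha|}\nabla^\alpha g\|_{L^2}.\tag{3}
$$
Metcalfe, Nakamura and Sogge [MNS] extended this to the full class of null systems, under the same conditions (2) and (3). Katayama and Kubo [KK] gave a proof without the scaling field, in which the obstacle enters through a local estimate with polynomial time weights. On black hole type backgrounds, [DHRT] derives global existence from a "black box" linear estimate.

All these conditions are sufficient ones. In [MS] it is remarked that decay like $t^{-3-\delta}$ would suffice, that $t^{-1-\delta}$ might, and that a theorem for arbitrary obstacles "seems doubtful". For stable trapping there is numerical evidence of turbulence [BCPS], and Kehle and Moschidis [KM] prove inflation of higher Sobolev norms on Schwarzschild–AdS. I know of no earlier necessary condition on $\mathcal K$, and of no earlier connected exterior domain on which a null system was shown to blow up for arbitrarily small data.

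### New results

Let $P$ be the Dirichlet realization of $-\Delta$ on $\Omega$, and let $\mathcal R(z)=(P-z^2)^{-1}$ for $\operatorname{Im}z>0$. It is classical that $\mathcal R_R(z)=1_{\Omega_R}\mathcal R(z)1_{\Omega_R}$ continues meromorphically to $\mathbb C$ with no real poles, and gives the outgoing solution for $z>0$ [DZ, Ch. 4]. Unmarked norms are $L^2$ norms or $L^2$ operator norms.

We say that $\mathcal K$ **has quasimodes** if there are $\lambda_n\to\infty$ and $\varphi_n\in D(P)$, supported in one bounded set, such that
$$\|\varphi_n\|=1,\qquad \|(P-\lambda_n^2)\varphi_n\|=O(\lambda_n^{-\infty}).$$

Let $\Gamma_{ij}=x_i\partial_j-x_j\partial_i$ and $Y=(\nabla,\Gamma)$. We measure data by
$$
[f,g]_N=\sum_{|\alpha|\le N}\sup_\Omega\Big(\langle x\rangle|Y^\alpha f|+\langle x\rangle^2|Y^\alpha\nabla f|+\langle x\rangle^2|Y^\alpha g|\Big).
$$
Finally, with $Q(a,b)=\partial_ta\,\partial_tb-\nabla a\cdot\nabla b$, consider the null system
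$$
\begin{aligned}
\Box v_1&=\Box v_2=0,\\
\Box p&=2Q(v_1,v_1)+2Q(v_2,v_2),\\
\Box z&=Q(z,z)+Q(p,v_1).
\end{aligned}\tag{S}
$$

**Theorem 1.** *The following are equivalent.*

**(i)** *For some (equivalently, every) $R\ge3$ there are $C,M$ such that $\|\mathcal R_R(\lambda)\|\le C\lambda^M$ for $\lambda\ge1$.*

**(ii)** *$\mathcal K$ has no quasimodes.*

**(iii)** *For every $R$ there are $\sigma>0$, $\ell$ and $C$ such that smooth linear Dirichlet waves with data supported in $|x|\le R$ satisfy*
$$\|\partial v(t)\|_{L^2(\Omega_R)}\le C(1+t)^{-\sigma}\|\partial v(0)\|_{H^\ell}.$$

**(iv)** *For every null system there are $N$ and $\varepsilon_0>0$ such that (1) has a unique global smooth solution whenever $[f,g]_N\le\varepsilon_0$.*

**(v)** *For every $R$ there are $N$ and $\varepsilon_0>0$ such that the Dirichlet problem for (S) has a global smooth solution for all data supported in $|x|\le R$ with $[f,g]_N\le\varepsilon_0$.*

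The necessity is quantitative.

**Theorem 2.** *If $\mathcal K$ has quasimodes, there is $R$ with the following property. For every $N$ and $\kappa>0$ there are data $(f_n,g_n)$ for (S), supported in $|x|\le R$, with $\varepsilon_n=[f_n,g_n]_N\to0$, whose solutions satisfy*
$$\sup_x z(t,x)\to+\infty\quad\text{as }t\uparrow T_n,\qquad\text{for some } T_n\le\varepsilon_n^{-3-\kappa}.$$

The main new results are Theorem 2 and the resulting equivalence. Theorem 2 requires no symmetry and no information about the trapped set or the shape of the quasimodes. It applies, for example, to a hollow ball with an opening (§5). The form $Q$ is the standard null form, allowed in [MNS] and [KK]. The narrower class of [MS] omits it, and I do not claim necessity for that subclass.

The existence statement (iv) also strictly contains the exterior theorems of [MS] and [MNS].

* **More obstacles.** Condition (2) implies (i), but not conversely (§5). Any positive power of decay suffices.
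* **More data.** By Sobolev's inequality on dyadic annuli, the norm (3) of order $N+3$ controls $[f,g]_N$. It forces $(f,g)=(O(|x|^{-3/2}),O(|x|^{-5/2}))$, while we allow $(O(|x|^{-1}),O(|x|^{-2}))$. This is the critical rate: in $\mathbb R^3$, the equation $\Box u=u^3$ blows up for $f=0$, $g=\varepsilon\langle x\rangle^{-b}$ with $1<b<2$ [A].

Section 2 proves the equivalence of (i), (ii) and (iii), with (i) read as "for every $R$". Section 3 proves Theorem 2, and hence (v)⇒(ii). Section 4 derives (iv) from the resolvent bound for $R=3$, which follows from the bound for any $R\ge 3$. Since (iv)⇒(v) is trivial, this proves Theorem 1.

Throughout, $\beta$ is a smooth radial function equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$.

## 2. Linear theory

### 2.1. Smooth quasimodes, and (iii)⇒(ii)

Choose a real even Schwartz function $G$ with $G(1)=1$ and $\operatorname{supp}\widehat G\subset[-1,1]$. For $\lambda\ge1$ let $G_\lambda=G(\sqrt P/\lambda)$. By finite speed of propagation, $G_\lambda$ enlarges supports by at most $1$. It maps $L^2$ into $D(P^\infty)$, and
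$$
\|G_\lambda h\|_{H^j}\lesssim\lambda^j\|h\|,\qquad |1-G(s/\lambda)|\lesssim\lambda^{-2}|s^2-\lambda^2|.\tag{4}
$$

Suppose $\mathcal K$ has quasimodes. Take real or imaginary parts, apply $G_\lambda$, and normalize. Along a sequence $\lambda\to\infty$ we obtain real $\varphi\in D(P^\infty)$, supported in a fixed ball $|x|\le R_0$. With $e=(P-\lambda^2)\varphi$, they satisfy, for every $j$,
$$
\|\varphi\|=1,\quad\|\varphi\|_{H^j}\lesssim\lambda^j,\quad\|\varphi\|_{C^j}\lesssim\lambda^{j+2},\quad\|e\|_{H^j}=O(\lambda^{-\infty}).\tag{5}
$$
Let $\Phi\in C^\infty(\mathbb R\times\overline\Omega)$ be the linear Dirichlet wave with data $(\varphi,i\lambda\varphi)$. Since $\Box(e^{i\lambda t}\varphi)=e^{i\lambda t}e$, Duhamel's formula gives, for all fixed $\alpha$ and $b$,
$$
\sup_{|t|\le\lambda^b}\|\partial^\alpha(\Phi-e^{i\lambda t}\varphi)\|_{L^2\cap L^\infty}=O(\lambda^{-\infty}).\tag{6}
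$$
Applying (iii) to $\Phi$ at $t=\lambda^b$ would give $\lambda\lesssim\lambda^{\ell+1-b\sigma}$, which is false for large $b$. Thus (iii)⇒(ii).

### 2.2. (ii)⇒(i)

As in Burq [B], we use Hankel functions to show that a very large outgoing solution is relatively small away from the obstacle.

Suppose (i) fails for some $R$. Then there are $\lambda=\lambda_n\to\infty$ and $h\in L^2(\Omega_R)$ with $\|h\|=1$ such that the outgoing solution $u=\mathcal R(\lambda)h$ satisfies
$$A:=\|u\|_{L^2(\Omega_{2R})}\ge\lambda^n .$$
Expansion in spherical harmonics gives, for $r\ge R$,
$$
m(r):=\int_{|x|=r}|u|^2dS=\sum_{l\ge0}b_l\,y_l(\lambda r),\qquad b_l\ge0.
$$
Here, by the classical formula [DLMF, §10.49(iv)],
$$
y_l(s)=s^2|h^{(1)}_l(s)|^2=\sum_{j=0}^lt_j(s),\qquad t_j(s)=\frac{(2j)!\,(l+j)!}{4^j(j!)^2(l-j)!}\,s^{-2j}.
$$
In particular $m$ is nonincreasing, so $m(2R)\le A^2/R$. Green's formula gives $\lambda\sum b_l=|\operatorname{Im}\int h\bar u|\le A$. Note also that $t_0=1$ and
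$$
\frac{t_{j+1}(s)}{t_j(s)}=\frac{2j+1}{2j+2}\cdot\frac{(l+j+1)(l-j)}{s^2}.
$$
Let $s=2R\lambda$ and $s'\ge10s$.

* If $l\le4s$, the ratios at $s'$ are at most $1/5$. Hence $y_l(s')\le2$.
* If $l>4s$, the ratios at $s$ are at least $6$ for $j\le l/2$. With $J=\lceil l/2\rceil$,
$$
y_l(s')\le\sum_{j<J}100^{-j}6^{j-J}t_J(s)+100^{-J}y_l(s)\le3\cdot6^{-J}y_l(s)\le3e^{-\lambda}y_l(s).
$$

Therefore $m(r)\lesssim A+e^{-\lambda}A^2$ for $r\ge20R$.

Let $\vartheta$ be a cutoff equal to $1$ for $|x|\le21R$ and to $0$ for $|x|\ge22R$. The interior gradient estimate for the Helmholtz equation gives
$$
\|(P-\lambda^2)(\vartheta u)\|\lesssim1+\lambda\big(A^{1/2}+e^{-\lambda/2}A\big).
$$
Since $\|\vartheta u\|\ge A\ge\lambda^n$, the normalized functions $\vartheta u$ are quasimodes. ∎

### 2.3. Local decay, and (i)⇒(iii)

**Lemma 3.** *Let $R\ge2$, and suppose the bound in (i) holds for the radius $R+1$. There is $\ell$ with the following property. Let $w$ be smooth on $[0,T]\times\overline\Omega$, with $\Box_cw=H$ and $w|_{\partial\Omega}=0$. Suppose $H$ and the data are supported in $|x|\le R$. Then for every $j$, uniformly in $t\le T$ and in $T$,*
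$$
(1+t)\sum_{|\alpha|\le j}\|\partial^\alpha w(t)\|_{L^\infty(\Omega_R)}\lesssim\sum_{|\alpha|\le j+\ell}\Big(\|\partial^\alpha w(0)\|_\infty+\sup_{s\le t}(1+s)\|\partial^\alpha H(s)\|_\infty\Big).
$$

*Proof.* Rescale time so that $c=1$, and write $X=\mathcal R_{R+1}$. By conjugation and the absence of real poles, $\|X(\lambda)\|\lesssim\langle\lambda\rangle^M$ on $\mathbb R$ for some integer $M\ge0$.

Let $\mathcal R^0$ be the free resolvent. In the upper half plane,
$$
\beta\mathcal R=\mathcal R^0(\beta-[\Delta,\beta]\mathcal R),\qquad\mathcal R\beta=(\beta+\mathcal R[\Delta,\beta])\mathcal R^0 .
$$
Inserting $1=(1-\beta^2)+\beta^2$ in the resolvent identity gives Vodev's identity [V]:
$$
\begin{aligned}
\mathcal R(z)-\mathcal R(\lambda)={}&(z^2-\lambda^2)\mathcal R(z)(1-\beta^2)\mathcal R(\lambda)\\
&+\big(\beta+\mathcal R(z)[\Delta,\beta]\big)\big(\mathcal R^0(z)-\mathcal R^0(\lambda)\big)\big(\beta-[\Delta,\beta]\mathcal R(\lambda)\big).
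\end{aligned}
$$
After cutting off on both sides, this continues meromorphically in $z$ and $\lambda$.

Let $\lambda$ be real and $|z-\lambda|\le1$. The kernel $e^{iz|x-y|}/(4\pi|x-y|)$ shows that $\mathcal R^0(z)-\mathcal R^0(\lambda)$ is $O(|z-\lambda|\langle\lambda\rangle)$ from $L^2$ to $H^1$ on a fixed ball. Interior regularity gives $\|[\Delta,\beta]X(\lambda)\|\lesssim\langle\lambda\rangle^{M+1}$. So, away from poles,
$$
\|X(z)\|\le\|X(\lambda)\|+C|z-\lambda|\langle\lambda\rangle^{M+2}\big(1+\|X(z)\|\big).
$$
Hence $X$ is holomorphic and $O(\langle\lambda\rangle^M)$ on a disc about $\lambda$ of radius comparable to $\langle\lambda\rangle^{-M-2}$. By Cauchy's estimates, $X$, $X'$ and $X''$ are $O(\langle\lambda\rangle^{3M+4})$ on $\mathbb R$.

Let $\nu=3M+6$. Define $S(t)=0$ for $t<0$, and for $t\ge 0$ define
$$
S(t)=\int_0^t\frac{(t-s)^{\nu-1}e^{-(t-s)}}{(\nu-1)!}\,1_{\Omega_{R+1}}\frac{\sin s\sqrt P}{\sqrt P}1_{\Omega_{R+1}}\,ds .
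$$
Its Fourier–Laplace transform is $(1-iz)^{-\nu}X(z)$. On $\mathbb R$, this function and its first two derivatives are integrable. Thus $\|S(t)\|\lesssim\langle t\rangle^{-2}$.

For $t\le1$, the energy inequality bounds $\|\partial_t^iw(t)\|$. For later times, take a cutoff $\zeta(t)$ equal to $0$ near $t\le0$ and to $1$ for $t\ge1$. The function
$$\widetilde H=\Box(\zeta w)=\zeta H+2\zeta'\partial_tw+\zeta''w$$
is supported in $|x|\le R+1$. By Duhamel's formula,
$$
\partial_t^i(\zeta w)=S*(1+\partial_t)^\nu\partial_t^i\widetilde H\quad\text{on }\Omega_{R+1}.
$$
Take $\ell=\nu+6$. Since $\langle t\rangle^{-2}*\langle t\rangle^{-1}\lesssim\langle t\rangle^{-1}$, the right side of the lemma bounds $(1+t)\|\partial_t^iw(t)\|_{L^2(\Omega_{R+1})}$ for $i\le j+3$. Now apply local elliptic regularity repeatedly to $\Delta\partial_t^iw=\partial_t^{i+2}w-\partial_t^iH$, and then Sobolev's inequality. ∎

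The case $H=0$ gives (i)⇒(iii), with $\sigma=1$.

## 3. Blow-up: proof of Theorem 2

The first three equations of (S) produce a tiny potential that resonates with the quasimode for a very long time. Nirenberg's substitution $\psi=e^{-z}$ makes the last equation linear. We show by test functions that $\psi$ cannot remain positive.

### 3.1. The data

Take $\varphi$ and $\Phi$ as in (5) and (6), with $R_0\ge1$, and let $R=R_0+3$. Fix $A\ge N+13$ and put
$$
a=\lambda^{-A},\qquad T=a^{-3}\lambda^{24}.
$$
Implicit constants may depend on $A$ and $N$, but not on $\lambda$, which is large.

Set $v_1+iv_2=a\Phi$ and $p=v_1^2+v_2^2$. These functions solve the first three equations of (S) for all $t\in\mathbb R$ and vanish on $\partial\Omega$. The function $F=Q(p,v_1)$ is supported in $|x|\le R_0+|t|$. By (6), for $|t|\le2T$,
$$
F=F_0+F_1,\qquad F_0=-2a^3\varphi|\nabla\varphi|^2\cos\lambda t,\qquad\|F_1\|_{C^j}=O(\lambda^{-\infty}).\tag{7}
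$$
By (5), $\|F_0\|_{C^j}\lesssim a^3\lambda^{j+8}$.

To obtain compatible data for $z$, we switch the potential on before time $0$. Let $\zeta(t)$ be smooth, equal to $0$ for $t\le-\frac12$ and to $1$ for $t\ge-\frac14$. Solve the linear problem
$$
\Box\psi=-\zeta F\psi,\qquad\psi|_{\partial\Omega}=1,\qquad\psi=1\ \text{ for }t\le-1 .
$$
The solution is global and smooth up to the boundary. For $t\ge0$, the function $w=\psi-1$ is supported in $|x|<R+t$. Energy estimates for the time derivatives on $[-1,0]$, together with elliptic regularity, give
$$\|\partial^\alpha w(0)\|_\infty\lesssim a^3\lambda^{N+10}\le a\qquad(|\alpha|\le N+1).$$

For $t\ge0$, and as long as $\psi>0$, the function $z=-\log\psi$ solves $\Box z=Q(z,z)+F$ and vanishes on $\partial\Omega$. So $(v_1,v_2,p,z)$ is a smooth solution of (S) near $t=0$, and its data are therefore compatible to infinite order. They are supported in $|x|\le R$ and have size
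$$\varepsilon=[f,g]_N\lesssim\lambda^{N+3-A}.$$
By uniqueness for linear equations, any smooth solution with these data has the same $v_1,v_2,p$ and satisfies $e^{-z}=\psi$.

Choose $A$ so large that $(3+\kappa)(A-N-3)>3A+24$. Then $2T\le\varepsilon^{-3-\kappa}$ for large $\lambda$. It now suffices to show that $\psi$ has a zero in $[0,2T]\times\Omega$, since $\sup_xz\to+\infty$ at the first time of vanishing.

**Assume, for a contradiction, that $\psi>0$ on $[0,2T]\times\Omega$.**

### 3.2. Positivity bounds the average of $\psi$

Take $b\in C_c^\infty(\mathbb R^3)$ with $b\ge0$ and $b=1$ on $|x|\le R$. Let $h$ solve $-\Delta h=b$ in $\Omega$, vanishing on $\partial\Omega$ and at infinity. The maximum principle gives $0\le h\lesssim\langle x\rangle^{-1}$. Put
$$\mu(t)=\int_{\Omega_{R+2T}}\psi h\,dx\ge0.$$
Then $\mu(0)\lesssim T^2$ and $|\mu'(0)|\lesssim1$. By Green's formula,
$$
\mu''=\int(\Delta w-F\psi)h=\int b-\int b\psi-\int F\psi h .
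$$
By (7), $|F_0|h\le b/2$ and $|F_1|\le T^{-2}$. Hence
$$
\mu''+\tfrac12\int b\psi\le C+T^{-2}\mu .
$$
Integrating twice, for $t\le2T$ we get
$$
\mu(t)+\tfrac12\int_0^t(t-s)\int b\psi\,dx\,ds\le CT^2+2T^{-1}\int_0^t\mu .
$$
Gronwall's inequality gives $\mu\lesssim T^2$. Taking $t=2T$ then yields
$$
\frac1T\int_0^T\!\!\int_{\Omega_R}(\psi+|w|)\,dx\,dt\lesssim1.\tag{8}
$$

Fix $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$ and $\int\theta=1$. Write $\theta_T(t)=T^{-1}\theta(t/T)$, and define
$$
\Psi(x)=\int\theta_T\psi\,dt,\qquad\rho=\varphi^2|\nabla\varphi|^2,\qquad\chi=\rho^3 .
$$
We shall prove incompatible upper and lower bounds for $\int\chi\Psi$.

### 3.3. The upper bound

Test $\Box w=-F\psi$ against $\theta_T\varphi\cos\lambda t$. There are no boundary terms, since $w$ and $\varphi$ vanish on $\partial\Omega$. By (5),
$$\Box(\theta_T\varphi\cos\lambda t)=\theta_T\,e\cos\lambda t+O(\lambda^3T^{-2}),$$
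and this function is supported in $[0,T]\times\{|x|\le R_0\}$.

The key point is that the resonant term has a sign:
$$-F_0\,\varphi\cos\lambda t=2a^3\rho\cos^2\lambda t\ge0.$$
So (7) and (8) give
$$
0\le\mathcal J:=\iint\theta_T\,\psi\,\rho\cos^2\lambda t\,dx\,dt\lesssim a^{-3}\lambda^3T^{-1}=\lambda^{-21}.\tag{9}
$$

Next we remove the factor $\cos^2\lambda t$. By (5), $\|\rho\|_{C^j}\lesssim\lambda^{10+j}$. Since $\Delta\chi=3\rho^2\Delta\rho+6\rho|\nabla\rho|^2$, we have
$$
\chi\lesssim\lambda^{30},\qquad\lambda^2\chi+|\Delta\chi|+|F|\chi\lesssim\lambda^{22}\rho .
$$
Moreover,
$$
\Box(\chi\cos^2\lambda t)=2\lambda^2\chi-(4\lambda^2\chi+\Delta\chi)\cos^2\lambda t .
$$
Test $\Box\psi=-F\psi$ against $\theta_T\chi\cos^2\lambda t$. Both $\chi$ and $\nabla\chi$ vanish on $\partial\Omega$. Using $\psi>0$, (8) and (9), we get
$$
2\lambda^2\int\chi\Psi\lesssim\lambda^{22}\mathcal J+\lambda^{31}T^{-1}\lesssim\lambda .
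$$
Thus
$$
\int\chi\Psi\,dx\lesssim\lambda^{-1}.\tag{10}
$$

### 3.4. The lower bound

We have $\Psi\ge0$, $\Psi=1$ on $\partial\Omega$, and $\Delta\Psi=\int(\theta_T''+\theta_TF)\psi\,dt$. By (8),
$$
\|\Delta\Psi\|_{L^1(\Omega_R)}\lesssim T^{-2}+a^3\lambda^8\lesssim\lambda^{-31}.
$$
On $\Omega_R$ write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ is harmonic with the same boundary values as $\Psi$. The Green function of $\Omega_R$ lies between $0$ and $1/(4\pi|x-y|)$, so $\|\Psi_2\|_{L^1}\lesssim\lambda^{-31}$.

The function $\Psi_1$ dominates the harmonic function equal to $1$ on $\partial\Omega$ and to $0$ on $|x|=R$. Hence $\Psi_1\ge c_0>0$ on $\Omega_{R_0}$, with $c_0$ independent of $\lambda$. Therefore
$$
\int\chi\Psi\ge c_0\int\rho^3-C\lambda^{-1}.
$$
Finally, the inequalities of Poincaré and Hölder on the fixed set $\Omega_R$ give
$$
\Big(\int\rho^3\Big)^{1/3}\gtrsim\int\rho=\tfrac14\|\nabla(\varphi^2)\|^2\gtrsim\int\varphi^4\gtrsim1 .
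$$
So $\int\chi\Psi\gtrsim1$, contradicting (10) for large $\lambda$. This proves Theorem 2. ∎

## 4. Global existence: (i)⇒(iv)

The proof uses John's positivity argument [J], the cutoff method of Shibata and Tsutsumi [ST], and integration along rays as in [KK].

### 4.1. Notation and a free estimate

Let $Z=(\partial,\Gamma)$ and $|h|_m=\sum_{|\alpha|\le m}|Z^\alpha h|$. With $r=|x|$, put
$$
\tau=1+t+r,\qquad q_0=1+r,\qquad q_I=1+|c_It-r|,\qquad q=\min_{0\le I\le D}q_I,
$$
$$
\Lambda_I=\log(2+\tau/q_I),\qquad\Lambda=\max_{1\le I\le D}\Lambda_I,\qquad W=\tau^{-1}q^{-3/2}+\tau^{-3/2}q^{-1/2}.
$$
For $J\ge1$ we have $\max(q_0,q_J)\approx\tau$, and hence
$$
q_0^{-1}q_J^{-3/2}\lesssim\tau^{-1}\min(q_0,q_J)^{-3/2}.\tag{11}
$$
On an incoming segment $\{c_It+r=b,\ t,r\ge0\}$ we have $\tau\approx1+b$. There each $q_J-1$, $0\le J\le D$, is the modulus of an affine function of $t$ with fixed nonzero slope. So
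$$
\int_{\{c_It+r=b\}}W\,dt\lesssim(1+b)^{-1}.\tag{12}
$$

**Lemma 4.** *Let $V$ be smooth on $[0,T]\times\mathbb R^3$. If $|\Box_{c_I}V|\le q_0^{-1}W$, $|V(0)|\le q_0^{-1}$ and $|\partial V(0)|\le q_0^{-2}$, then $|V|\lesssim\tau^{-1}\Lambda_I$.*

*Proof.* Write $c=c_I$. The mean of a radial function $h$ over the sphere $|y-x|=ct$ is $(2rct)^{-1}\int_{|ct-r|}^{ct+r}\sigma h(\sigma)\,d\sigma$. By the formulas of Kirchhoff and Duhamel,
$$
|V|\lesssim\frac1\tau+\frac1r\int_{|ct-r|}^{ct+r}\frac{db}{1+b}+\frac1r\int_0^t\!\int_{|r-c(t-s)|}^{r+c(t-s)}W(s,\sigma)\,d\sigma\,ds .
$$
In the last integral, $b=cs+\sigma$ lies in $[|ct-r|,ct+r]$. By (12), the last term is therefore bounded by a multiple of the second. The second term is at most
$$\min\Big(\frac2{q_I},\ \frac1r\log\frac{1+ct+r}{q_I}\Big)\lesssim\tau^{-1}\Lambda_I.\qquad∎$$

### 4.2. The bootstrap

We use the standard local theory ([KSS, Theorem 9.4 and Lemma 9.6], in the form used in [MS] and [MNS]). Small compatible data of bounded support have a unique local smooth solution. It has finite speed of propagation, and it continues as long as $\partial^\alpha u$, $|\alpha|\le2$, remain uniformly small.

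It suffices to treat data of bounded support, with estimates independent of the support. Indeed, cutting off the data on a large dyadic annulus preserves compatibility and increases $[f,g]_N$ by at most a fixed factor. As the annulus recedes, the corresponding solutions eventually agree on each compact set.

Take $\ell$ from Lemma 3 with $R=2$, and set
$$
k=100(\ell+6)+3,\qquad m=k+\ell+4,\qquad n=2k-1,\qquad N=2n+2 .
$$
Let $[f,g]_N\le\varepsilon$. Compute the time derivatives at $t=0$ from the equation. Every nonlinear term is $O(\varepsilon^2q_0^{-3})$ there, so inductively
$$
q_0|u(0)|_{2n}+q_0^2|\partial u(0)|_{2n}\lesssim\varepsilon.\tag{13}
$$

Let $\delta=C_0\varepsilon$, where $C_0$ will be large and $\delta$ small. Assume that on $[0,T]\times\Omega$, for all $I$,
$$
|u^I|_{k+1}\le\delta\tau^{-1}\Lambda_I,\qquad|\partial u^I|_k\le\delta q_0^{-1}q_I^{-3/4}.\tag{14}
$$
We shall prove (14) with $\delta/2$ in place of $\delta$. By (13), continuity and the local theory, this gives (iv). Implicit constants below are independent of $C_0$, $\varepsilon$, $T$ and the support.

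Note that (14) implies $|\partial u|_k\lesssim\delta/\tau$. To see this, use the second bound where $q_0\approx\tau$, and the first where $q_I\approx\tau$.

### 4.3. A crude bound at high order

Let $\Box_\gamma$ be the operator $h\mapsto\big(\Box_{c_I}h^I-\sum\gamma^{IJ,jk}(u,\partial u)\partial_j\partial_kh^J\big)_I$. For $h$ vanishing on $\partial\Omega$ there is an energy norm $\mathcal E[h]\approx\|\partial h\|$ such that [MS, Lemma 2.1]
$$
\frac d{dt}\mathcal E[h]\lesssim\|\Box_\gamma h\|+\frac{\delta}{1+t}\mathcal E[h].\tag{15}
$$

For $|\alpha|\le n$, the expression $\Box_\gamma Z^\alpha u$ is a sum of products of factors $Z^{\alpha'}u$ and $Z^{\alpha'}\partial u$, with bounded coefficients. In each product, all orders $|\alpha'|$ are at most $n$ and their sum is at most $2k$. So at most one order exceeds $k$. Products with only two factors contain only factors $Z^{\alpha'}\partial u$. Thus
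$$
|\Box_\gamma Z^\alpha u|\lesssim\delta\tau^{-1}|\partial u|_n+\delta^2\tau^{-2}\Lambda^2|u|_n .
$$

For $h$ of bounded support and $r\ge1$, radial integration gives $r\int_{S^2}|h(r\omega)|^2d\omega\le\|\nabla h\|^2$. Together with Poincaré's inequality, this gives $\|h\|_{L^2(\Omega_2)}\lesssim\|\nabla h\|$. Since $\int_1^\infty\tau^{-4}\Lambda^4r\,dr\lesssim(1+t)^{-2}$, we obtain
$$\|\tau^{-2}\Lambda^2h\|\lesssim(1+t)^{-1}\|\nabla h\|.$$
Set $E_Z=\sum_{|\alpha|\le n}\|\partial Z^\alpha u\|$ and $E_\partial=\sum_{|\alpha|\le n}\|\partial\partial^\alpha u\|$. The preceding argument, applied with $Z$ and with $\partial$, shows that for $|\alpha|\le n$
$$
\|\Box_\gamma Z^\alpha u\|\lesssim\frac{\delta E_Z}{1+t},\qquad\|\Box_\gamma\partial^\alpha u\|\lesssim\frac{\delta E_\partial}{1+t}.
$$

Elliptic regularity gives
$$E_\partial\lesssim\sum_{j\le n}\mathcal E[\partial_t^ju]+\sum_{|\alpha|<n}\|\partial^\alpha F\|.$$
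The last sum is $O(\delta E_\partial)$ and can be absorbed. Applying (15) to $\partial_t^ju$ yields $E_\partial\lesssim\varepsilon(1+t)^{C\delta}$.

Next apply (15) to $\beta Z^\alpha u$. The term $[\Box_\gamma,\beta]Z^\alpha u$ is supported in $|x|\le2$ and has norm $O(E_\partial)$. Also $E_Z\lesssim\sum_{|\alpha|\le n}\mathcal E[\beta Z^\alpha u]+E_\partial$. For small $\delta$, Gronwall's inequality gives $E_Z\lesssim\varepsilon(1+t)^2$. By the Sobolev inequality $\|h\|_\infty\lesssim\|\nabla h\|_{H^1}$,
$$
|u|_{n-1}\lesssim\varepsilon\tau^2.\tag{16}
$$

### 4.4. Interpolation

Consider the cells $[t-1,t]\times[r,r+1]\times S^2$, $r\ge1$, in polar coordinates, and the cells $[t-1,t]\times\overline{\Omega_2}$. On each cell, $\sup|h|_j$ is uniformly equivalent to the $C^j$ norm on a fixed compact model, and our weights are comparable to constants.

To allow $t<1$, extend $u$ to $-1\le t\le0$ by its Taylor polynomial in $t$ of degree $n$. By (13), the extension obeys (14) and (16) up to constants, with the weights evaluated at $t=0$.

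The gap between the orders in (14) and (16) is $k-3=100(\ell+6)$. So the interpolation inequality for $C^j$ norms, with exponent $1/100$, gains $\ell+6$ derivatives. With
$$\delta_1=\delta^{0.99}\varepsilon^{0.01}=C_0^{-0.01}\delta,\qquad\eta=1/25,$$
it gives
$$
|u|_{m+3}\lesssim\delta_1\tau^{-1+\eta},\qquad|\partial u^I|_{m+2}\lesssim\delta_1\tau^\eta q_0^{-1}q_I^{-3/4}.\tag{17}
$$

### 4.5. Improving the bound on $\partial u$

Fix $I$, and write $c=c_I$, $D_\pm=\partial_t\pm c\partial_r$ and $V=Z^\alpha u^I$. For $r\ge1$,
$$
D_+D_-(rV)=rZ^\alpha F^I+c^2r^{-1}\sum_{i<j}\Gamma_{ij}^2V.\tag{18}
$$

**Incoming rays.** Let $|\alpha|\le m+1$. By (17) and (11), the right side of (18) is
$$O\big(\delta_1\tau^{3\eta}W+\delta_1q_0^{-1}\tau^{-1+\eta}\big).$$
Integrate along the incoming ray from time $0$. By (12) and (13), $|D_+(rV)|\lesssim\delta_1\tau^{-1+3\eta}$. Hence
$$
|\bar\partial V|:=|D_+V|+r^{-1}|\Gamma V|\lesssim\delta_1q_0^{-1}\tau^{-1+3\eta}.\tag{19}
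$$

**Null terms.** For the null covector $\xi=(-c,x/r)$ we have
$$
\partial h=\xi\,\partial_rh+O(|\bar\partial h|),\qquad\partial^2h=\xi\otimes\xi\,\partial_r^2h+O(|\bar\partial\partial h|).
$$
So every null form of speed $c$ is bounded by products in which one factor carries $\bar\partial$. Since rotations preserve the null cone, $Z^\alpha$ of a null form is a sum of null forms in the functions $Z^{\alpha'}u$, $|\alpha'|\le|\alpha|$.

**Outgoing rays.** Now let $|\alpha|\le m$. By (17) and (19), the terms on the right of (18) are bounded by $C\delta_1$ times the following quantities.

| Term | Bound |
|---|---|
| angular term | $q_0^{-1}\tau^{-1+\eta}$ |
| order at least three | $\tau^{-2+3\eta}$ |
| quadratic in $u^J,u^L$, with $c_J=c_L=c$ | $q_0^{-1}\tau^{-1+4\eta}q_I^{-3/4}$ |
| quadratic, with $c_J\ne c=c_L$ (or conversely) | $\tau^{2\eta}q_0^{-1}q_J^{-3/4}q_I^{-3/4}$ |
| quadratic, with $c_J\ne c$ and $c_L\ne c$ | $\tau^{2\eta}q_0^{-1}(q_J^{-3/2}+q_L^{-3/2})$ |

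Let $\hat q$ be the minimum of $q_0$ and those $q_J$ with $c_J\ne c$. Every entry of the table is
$$\lesssim q_I^{-3/4}\,\hat q^{-11/10}.$$
For the first three entries use $q_0,q_I\lesssim\tau$. For the fourth use $\tau\lesssim q_0q_J$, and for the fifth use (11).

Along an outgoing ray $r-ct=\text{const}$, the weight $q_I$ is constant and $\int\hat q^{-11/10}dt\lesssim1$. Followed backwards, the ray reaches $r=1$ or $t=0$. At that point $|D_-(rV)|\lesssim\delta_1q_I^{-3/4}$, by (17) or (13) respectively. Integrating (18) gives the same bound along the whole ray.

Combine this with (19), and use the first bound of (17) for $r\le1$. We obtain
$$
|\partial u^I|_m\lesssim\delta_1q_0^{-1}q_I^{-3/4}.\tag{20}
$$
For large $C_0$, this improves the second bound in (14).

### 4.6. Improving the bound on $u$

We claim that
$$
|F|_{k+1}+\sum_{|\alpha|\le m-1}|\partial^\alpha F|\lesssim\delta^2q_0^{-1}W.\tag{21}
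$$
Expand the left side into products, and call a factor *differentiated* if it contains at least one $\partial$.

* If a product has at least two differentiated factors, use (20) and (11).
* If it has exactly one, then it has at least two other factors. By (17) and (20), it is $O(\delta^3q_0^{-1}q^{-3/4}\tau^{-2+2\eta})$.
* If it has none, then it has at least three factors, each of order at most $k+1$. (In $\partial^\alpha F$ this occurs only for $\alpha=0$.) By (14), it is $O(\delta^3\tau^{-3}\Lambda^3)$, and $\Lambda^3\lesssim(\tau/q)^{1/2}$.

In each case (21) follows.

Let $U$ solve $\Box_{c_I}U=\beta F^I$ in $[0,T]\times\mathbb R^3$ with data $\beta(f^I,g^I)$. By Lemma 4, (13) and (21),
$$|\partial^\alpha U|\lesssim\frac{\varepsilon+\delta^2}{1+t}\qquad(r\le2,\ |\alpha|\le m-1).$$
The function $w=u^I-\beta U$ vanishes on $\partial\Omega$, has data supported in $r\le2$, and satisfies
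$$
\Box_{c_I}w=(1-\beta^2)F^I-[\Box_{c_I},\beta]U .
$$
This source is supported in $r\le2$. Its derivatives up to order $m-2=k+2+\ell$ are $O((\varepsilon+\delta^2)/(1+t))$. Lemma 3 therefore gives
$$
\sum_{|\alpha|\le k+2}|\partial^\alpha u^I|\lesssim\frac{\varepsilon+\delta^2}{1+t}\quad\text{on }\Omega_2.\tag{22}
$$

Finally, $\Box_{c_I}(\beta u^I)=\beta F^I+[\Box_{c_I},\beta]u^I$ in $\mathbb R^3$, and $W\gtrsim(1+t)^{-1}$ for $r\le2$. By (13), (21) and (22), Lemma 4 applies to $Z^\alpha(\beta u^I)$ for $|\alpha|\le k+1$. Together with (22), it gives
$$
|u^I|_{k+1}\lesssim(\varepsilon+\delta^2)\tau^{-1}\Lambda_I .
$$
Choose $C_0$ large and then $\varepsilon$ small. Both bounds in (14) now hold with $\delta/2$. This proves (iv) and completes the proof of Theorem 1. ∎

## 5. Comparison with exponential decay, and examples

### Condition (2) implies (i)

Let $g\in L^2(\Omega_3)$ and $\lambda\ge1$. The function $G_\lambda g\in D(P^\infty)$ is supported in $|x|\le4$. Take the Laplace transform of the wave with data $(0,G_\lambda g)$. By (2), (4) and Poincaré's inequality,
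$$\|\mathcal R(\lambda+is)G_\lambda g\|_{L^2(\Omega_3)}\lesssim\lambda\|g\|\qquad\text{uniformly in }s>0.$$
By (4) and the spectral theorem, $\|\mathcal R(\lambda+is)(1-G_\lambda)\|\lesssim\lambda^{-2}$. Letting $s\to0$ gives $\|\mathcal R_3(\lambda)\|\lesssim\lambda$.

### Global existence without exponential decay

Suppose that $x_3n_3\ge0$ on $\partial\mathcal K$, where $n$ is the normal pointing out of $\mathcal K$. This holds for every finite disjoint union of smooth convex bodies, each symmetric about the plane $x_3=0$. No curvature or separation condition is needed.

We use the vertical multiplier of Chandler-Wilde, Spence, Gibbs and Smyshlyaev [CSGS], who prove polynomial resolvent bounds by this method. For real $\varphi\in D(P)$ of bounded support, Rellich's identity reads
$$
\int(P-\lambda^2)\varphi\,\big(x_3\partial_3\varphi+\tfrac12\varphi\big)=\|\partial_3\varphi\|^2+\tfrac12\int_{\partial\mathcal K}x_3n_3|\partial_n\varphi|^2 .
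$$
For normalized $\varphi$ supported in a fixed ball, the right side is $\gtrsim1$ by Poincaré's inequality. For quasimodes, the left side would be $O(\lambda^{-\infty})$. So (ii) holds, and hence (iv).

Now take two such bodies with flat faces opposite each other, in the planes $x_1=0$ and $x_1=d$. Between the faces, let
$$\varphi=b(x_2,x_3)\sin\lambda x_1,\qquad \lambda\in(\pi/d)\mathbb N,$$
where $b$ is a bump function supported within the faces. Then $\varphi\in D(P^\infty)$ and $\|(P-\lambda^2)\varphi\|=O(1)$. By Duhamel's formula, the wave with data $(\varphi,i\lambda\varphi)$ keeps local energy norm $\gtrsim\lambda$ up to time $c'\lambda$, for some $c'>0$. Condition (2) would give $\lambda\lesssim\lambda^2e^{-cc'\lambda}$, which is false for large $\lambda$. So (2) fails for this obstacle, although (iv) holds.

### Blow-up for a hollow ball with an opening

Suppose $\Omega$ contains an open ball $B$ centred at $0$, and the opening $\partial B\setminus\partial\mathcal K$ has closure in $\{x_3>0\}$. In spherical coordinates, consider the Dirichlet eigenfunctions of $B$
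$$j_l(\lambda_lr)\sin^l\!\vartheta\,\cos l\phi,$$
with $\lambda_l\approx l$ given by the first positive zero of $j_l$. After normalization, they are exponentially small in $H^1(B\cap\{x_3>c\})$ for every $c>0$, because of the factor $\sin^l\vartheta$.

Multiply them by a cutoff that equals $1$ on $\{x_3\le c\}$, for a small $c>0$, and vanishes near the opening. Extend the result by zero to $\Omega$. These whispering gallery modes are quasimodes for $\mathcal K$. By Theorem 2, the system (S) blows up in $\Omega$ for arbitrarily small, smooth, compactly supported data.

## References

[A] F. Asakura, Existence of a global solution to a semi-linear wave equation with slowly decreasing initial data in three space dimensions, *Comm. PDE* 11 (1986).

[B] N. Burq, Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel, *Acta Math.* 180 (1998).

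[BCPS] G. Benomio, A. Cárdenas-Avendaño, F. Pretorius, A. Sullivan, On turbulence for spacetimes with stable trapping, arXiv:2411.17445.

[CSGS] S. Chandler-Wilde, E. Spence, A. Gibbs, V. Smyshlyaev, High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis, arXiv:1708.08415.

[DHRT] M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes, arXiv:2212.14093.

[DLMF] *NIST Digital Library of Mathematical Functions*.

[DZ] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[J] F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, *Manuscripta Math.* 28 (1979).

[KK] S. Katayama, H. Kubo, An alternative proof of global existence for nonlinear wave equations in an exterior domain, *J. Math. Soc. Japan* 60 (2008), 1135–1170; arXiv:0706.1833.

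[KM] C. Kehle, G. Moschidis, Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes, arXiv:2604.12118.

[KSS] M. Keel, H. Smith, C. Sogge, Global existence for a quasilinear wave equation outside of star-shaped domains, *J. Funct. Anal.* 189 (2002).

[MNS] J. Metcalfe, M. Nakamura, C. Sogge, Global existence of quasilinear, nonrelativistic wave equations satisfying the null condition, *Japan. J. Math.* 31 (2005); arXiv:math/0409363.

[MS] J. Metcalfe, C. Sogge, Hyperbolic trapped rays and global existence of quasilinear wave equations, *Invent. Math.* 159 (2005), 75–117.

[ST] Y. Shibata, Y. Tsutsumi, On a global existence theorem of small amplitude solutions for nonlinear wave equations in an exterior domain, *Math. Z.* 191 (1986).

[V] G. Vodev, Semi-classical resolvent estimates and regions free of resonances, *Math. Nachr.* 287 (2014).
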